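# Feedback Nash equilibria without noise: global analytic solutions of the Nash system and the mean field limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feedback Nash equilibria of an $N$-player differential game are described by a system of Hamilton–Jacobi equations. Without noise this system is not hyperbolic, and the convergence theory for feedback equilibria has relied on nondegenerate idiosyncratic noise. We remove that assumption for real-analytic, displacement monotone data. For every horizon and all large $N$, the system has a global analytic solution, with estimates independent of $N$ and of the noise, which may be zero. The equilibria converge to the mean field game. Under strong monotonicity the results are uniform in the horizon, both for deterministic games and for games with quadratic control cost. Analyticity cannot be replaced by smoothness: we give $C^\infty$ displacement monotone data for which the deterministic system has no classical solution for any $N\ge2$ and any horizon.

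## 1. Introduction

### 1.1 The problem

Consider $N$ players with states $X=(X^1,\dots,X^N)\in(\mathbb R^d)^N$, with dynamics and costs
$$dX_t=\alpha_t\,dt+\Sigma\,dW_t,\qquad J^i=\mathbb E\Big[\int_0^TL^i(X_t,\alpha^i_t)\,dt+G^i(X_T)\Big].$$
Here $W$ is a Brownian motion, $\Sigma$ is any constant matrix, possibly zero, and $L^i$ is convex in the control. Put $H^i(x,p)=\sup_a\{-a\cdot p-L^i(x,a)\}$, $D_j=D_{x^j}$ and $\mathcal L=\frac12\operatorname{tr}(\Sigma\Sigma^\top D^2)$. Feedback (closed-loop) equilibria are described by the *Nash system*
$$\partial_tu^i+\mathcal Lu^i-H^i(x,D_iu^i)-\sum_{j\ne i}D_pH^j(x,D_ju^j)\cdot D_ju^i=0,\qquad u^i(T)=G^i.\tag{1}$$

Take $\Sigma=0$ and $H^i=\frac12|p|^2$. Up to a transport term, the linearized system has symbol $(\mathbf 1_{i\ne j}D_ju^i\cdot\xi_j)_{ij}$. For $\xi$ supported on players 1 and 2, this matrix has the eigenvalues $\pm\sqrt{(D_2u^1\cdot\xi_2)(D_1u^2\cdot\xi_1)}$. They are imaginary for some $\xi$ as soon as the two players influence each other. So (1) is ill posed, however large $N$ is. We ask whether it has global solutions nevertheless, and whether they converge to the mean field game.

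### 1.2 Previous results

*Deterministic feedback equilibria.* Bressan [Br] explains the generic failure of hyperbolicity. Positive results cover linear-quadratic games, some games with a one-dimensional state [BS], and local-in-time analytic theory [PC].

*Convergence of feedback equilibria.* This was proved by Cardaliaguet, Delarue, Lasry and Lions [CDLL] through the master equation, and by Lacker [La] by compactness. Displacement monotone games are treated by Cirant and Redaelli [CR], Cirant, Jackson and Redaelli [CJR], and Jackson and Mészáros [JM]. All of these use nondegenerate idiosyncratic noise. The closest results to ours are the joint limits of [CR] and [CJR], in which the $N$-player game has viscosity $\sigma_N>0$ tending to zero slowly enough. With degenerate noise, convergence is known for open-loop and distributed equilibria [FS, JT, LM], and the limiting master equation is well posed [BMM].

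*Uniformity in time.* Redaelli [Re] recently obtained the first uniform-in-time convergence result for the Nash system, in the linear-quadratic case. The nonlinear problem is raised in [CR]. Cohen and Zitridis [CZ] obtain horizon-independent estimates for nonlinear games with open-loop controls.

### 1.3 Assumptions

On $E=(\mathbb C^d)^N$ we use the norms $|z|_\infty=\max_i|z^i|$ and $|z|_2=(\sum_i|z^i|^2)^{1/2}$, and the tubes $\Omega_r=\{|\operatorname{Im}z|_\infty<r\}$. Define
$$b^i(x,p)=-D_pH^i(x,p^i),\qquad f^i(x,p)=-D_iH^i(x,p^i),\qquad g^i(x)=D_iG^i(x),$$
and write $b_x,b_p,f_x,f_p,g_x$ for the Jacobian matrices. Fix $r_0,\lambda,\Lambda>0$ and $\mu\ge0$.

**(A) Analyticity and mean field scaling.** The real functions $H^i,G^i$ extend holomorphically to $x\in\Omega_{2r_0}$, $|\operatorname{Im}p|<2r_0$, and there
$$|D^2_{(x^i,p)}H^i|+|D_i^2G^i|\le\Lambda,\qquad |D_jH^i|+|D_jG^i|\le\Lambda/N\quad(j\ne i).$$
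At real points, $D^2_pH^i\ge\lambda I$.

**(M) Displacement monotonicity.** At real points, for all real $\xi,\eta$,
$$Q(\xi,\eta):=\xi\cdot(f_x\xi+f_p\eta)-\eta\cdot(b_x\xi+b_p\eta)\ge\Big(\mu-\frac\Lambda N\Big)(|\xi|_2^2+|\eta|_2^2),\qquad \xi\cdot g_x\xi\ge-\frac\Lambda N|\xi|_2^2 .$$

For $\mu=0$, (M) is the $N$-player form of the displacement monotonicity of [GMMZ]. The term $\Lambda/N$ allows for the omission of a player from his own empirical measure. The players need not be symmetric, and $H^i$ need not be separable.

We treat two cases together.

- **Case I.** $\mu=0$ and $\Sigma$ is arbitrary. Constants depend only on $d,r_0,\lambda,\Lambda,T$.
- **Case II.** $\mu>0$, and either $\Sigma=0$, or $H^i=\frac12|p|^2-F^i(x)$ and $\Sigma$ is arbitrary. Constants depend only on $d,r_0,\lambda,\Lambda,\mu$, and **not on $T$**.

### 1.4 Results

The decoupling field $P$ of the open-loop Pontryagin system solves
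$$\partial_tP+\mathcal LP+DP\,b(x,P)+f(x,P)=0,\qquad P(T)=g.\tag{2}$$
It is constructed in Section 3. Call a $C^{1,2}$ solution of (1) *regular* if, for some $r>0$, every $u^i(t,\cdot)$ extends holomorphically to $\Omega_r$, with $D^2u^i$ and $D_ju^i$ $(j\ne i)$ bounded on $[0,T]\times\Omega_r$.

**Theorem 1.** *Assume (A) and (M), in Case I or II. There are $N_0,C,r_*>0$ such that the following hold for $N\ge N_0$.*

*(a) System (1) has exactly one regular solution on $[0,T]$, and it is holomorphic on $\Omega_{r_*}$. The feedbacks $\alpha^i=-D_pH^i(x,D_iu^i)$ are Lipschitz in $x$ and form a Nash equilibrium from every initial time and state.*

*(b) At all real points, for $j\ne i$,*
$$|D_i^2u^i|\le C,\qquad |D_ju^i|+|D_jD_iu^i|+|D_iu^i-P^i|\le C/N.$$

*(c) Let $X$ be the equilibrium trajectory, and let $X^{\rm ol}$ be driven by $b(x,P)$, with the same initial state and noise. Then $\sup_t|X_t-X^{\rm ol}_t|_\infty\le C/N$ almost surely.*

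*(d) In Case I, as $\Sigma\to0$ with $N$ fixed, $u$ converges locally uniformly to the solution for $\Sigma=0$, together with all its space derivatives.*

For the mean field limit, let $H^i(x,p)=\mathcal H(x^i,p,m^i_x)$ and $G^i(x)=\mathcal G(x^i,m_x^i)$, where $m^i_x=\frac1{N-1}\sum_{j\ne i}\delta_{x^j}$. Let player $i$ have noise $\sigma W^i+\sigma_0W^0$ with $\sigma,\sigma_0\ge0$. The mean field equilibrium is described by
$$\begin{aligned}d\bar X&=\bar\alpha\,dt+\sigma\,dW+\sigma_0\,dW^0,&\bar\alpha&=-D_p\mathcal H(\bar X,\bar Y,m_t),\\ d\bar Y&=D_x\mathcal H(\bar X,\bar Y,m_t)\,dt+dM,&\bar Y_T&=D_x\mathcal G(\bar X_T,m_T),\end{aligned}$$
where $m_t=\operatorname{Law}(\bar X_t\mid W^0)$ and $M$ is a martingale; see [JT, BMM] for its solvability. Take a square-integrable solution and conditionally independent copies $(\bar X^i,\bar Y^i,\bar\alpha^i)$ driven by $(W^i,W^0)$. Define the sampling error
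$$\vartheta_N=\sup_t\mathbb E\big|D_{(x,p)}\mathcal H(\bar X^1_t,\bar Y^1_t,m^1_{\bar X_t})-D_{(x,p)}\mathcal H(\bar X^1_t,\bar Y^1_t,m_t)\big|^2+\mathbb E\big|D_x\mathcal G(\bar X^1_T,m^1_{\bar X_T})-D_x\mathcal G(\bar X^1_T,m_T)\big|^2 .$$
If these gradients are $W_1$-Lipschitz in the measure, then $\vartheta_N\to0$ by the law of large numbers.

**Theorem 2.** *Under the hypotheses of Theorem 1, the feedback equilibrium started from $X_0^i=\bar X^i_0$ satisfies*
$$\sup_{t\le T}\frac1N\sum_i\mathbb E\big(|X^i_t-\bar X^i_t|^2+|\alpha^i_t-\bar\alpha^i_t|^2\big)\le C(\vartheta_N+N^{-2}).$$

For example, let $\mathcal G=\frac\nu2|x|^2+k*m(x)$ and $\mathcal H=\frac12|p|^2-\mathcal G$. Case II applies if $k=\sqrt{1+|x|^2}$ and $\nu>0$, or if $k$ is a Gaussian and $\nu>2\|D^2k\|_\infty$. Since $Dk$ is bounded, $\vartheta_N\le C/N$. The mean square error is then $O(1/N)$, uniformly in $T$, $\sigma$ and $\sigma_0$.

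**Theorem 3.** *Let $d=1$, $\Sigma=0$ and $H^i=\frac12p^2$. There is $k\in C_c^\infty(\mathbb R)$ such that the costs $G^i=\frac12(x^i)^2+k*m^i_x(x^i)$ satisfy (M) with $\mu=0$, but (1) has no solution in $C^{1,2}([0,T]\times\mathbb R^N)$ for any $N\ge2$ and any $T>0$.*

To my knowledge, Theorems 1 and 2 give the first global existence and convergence theory for exact feedback equilibria in a general nonlinear class of games without idiosyncratic noise. They also appear to give the first uniform-in-time convergence result for a Nash system of the form (1) that is not linear-quadratic, even with nondegenerate noise.

We make no claim about non-analytic equilibria of an analytic game. Also, as in [CJR, JM], we require $D_jH^i$ and $D_jG^i$ to be bounded, so the quadratic interactions of [Re] are not covered.

### 1.5 Method

The key idea comes from Bensoussan, Wong, Yam and Yuan [BWYY], who study deterministic mean field *control*. They differentiate the pairing of the forward and backward Jacobian flows. This bounds the decoupling field independently of the horizon, first in mean square and then pointwise. The bound keeps the solution in a region where the optimal control is well defined (their cone condition), and lets local solutions be pasted together. The pairing itself goes back to the theory of monotone forward-backward equations [PW].

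We use this scheme to extend $P$ to a complex tube whose $|\cdot|_\infty$-width is independent of $N$, and to show that its flow contracts in that tube. Following [CJR], we then view the differentiated Nash system as a perturbation of (2). The perturbation loses a derivative, which [CJR] recover from the noise. We recover it from the contraction, by a Cauchy–Kovalevskaya argument with weights of Nagumo type (compare [Wa, Ca]).

## 2. Preliminaries

In Sections 2–6, $N$ is large in terms of the permitted constants.

For a matrix $M$ with $d\times d$ blocks $M_{ij}$, set
$$\|M\|_*=\max_i|M_{ii}|+N\max_{i\ne j}|M_{ij}|.$$
This norm is submultiplicative and invariant under transposition. It dominates the operator norms $\|\cdot\|_{2\to2}$ and $\|\cdot\|_{\infty\to\infty}$. We also have
$$\|M\|_{2\to2}\le\|M\|_{\infty\to2},\qquad \sum_{i,j}|M_{ij}|^2\le d\,\|M\|_{\infty\to2}^2.\tag{3}$$
For the second inequality, average $|M\zeta|_2^2$ over $\zeta\in\{\pm1\}^{Nd}$.

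Cauchy's inequality, applied on complex lines, has no dimensional constant. If a holomorphic map is bounded by $m$ on the $|\cdot|_\infty$-ball of radius $r$ about $z$, then its derivative at $z$ in a direction $\zeta$ is at most $m|\zeta|_\infty/r$.

Thus (A) implies that on $\Omega_{r_0}\times\Omega_{r_0}$ the matrices $b_x,b_p,f_x,f_p,g_x$ are bounded in $\|\cdot\|_*$, and are Lipschitz from $|\cdot|_\infty$ to $\|\cdot\|_*$. The matrices $b_p$ and $f_p$ are block diagonal.

**Lemma 4.** *Let $U(s,\tau)$, $s\ge\tau$, be the propagator of $\xi'=M(s)\xi$.*

*(i) Suppose $\|U(s,\tau)\|\le Ke^{-2\gamma(s-\tau)}$ in a submultiplicative norm. If $M$ is changed by at most $\gamma/K$ in that norm, the new propagator is bounded by $Ke^{-\gamma(s-\tau)}$.*

*(ii) If $\|M\|_*\le C$ and $U$ decays exponentially in $\|\cdot\|_{2\to2}$, then for large $N$ it decays exponentially in $\|\cdot\|_*$. The new constants and the threshold for $N$ depend only on the given constants.*

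*Proof.* Part (i) follows from Duhamel's formula and Gronwall's lemma.

For (ii), split $M=M_{\rm d}+M_{\rm o}$ into its block diagonal and off-diagonal parts. Every block row and block column of $M_{\rm o}$ has Euclidean operator norm at most $CN^{-1/2}$. By (i), deleting the $i$-th block column of $M_{\rm o}$ preserves exponential decay. The modified system leaves the $i$-th coordinate space invariant and acts on it through $M_{ii}$. Hence the propagator $U_{\rm d}$ of $M_{\rm d}$ decays exponentially.

Two applications of Duhamel's formula give
$$\begin{aligned}U(s,\tau)=U_{\rm d}(s,\tau)&+\int_\tau^sU_{\rm d}(s,s_1)M_{\rm o}(s_1)U_{\rm d}(s_1,\tau)\,ds_1\\&+\iint_{\tau<s_1<s_2<s}U_{\rm d}(s,s_2)M_{\rm o}(s_2)U(s_2,s_1)M_{\rm o}(s_1)U_{\rm d}(s_1,\tau)\,ds_1ds_2.\end{aligned}$$
Every block of $M_{\rm o}UM_{\rm o}$ is at most $CN^{-1}\|U\|_{2\to2}$. So each of the three terms decays exponentially in $\|\cdot\|_*$. ∎

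By transposition, the lemma also applies to equations $\partial_sU=UM$.

## 3. The pairing estimate and the open-loop field

Fix a set $I$ of players. For real processes indexed by $I$, consider on $[t,T]$ the system
$$d\xi=(b_x\xi+b_p\eta+e_1)\,ds,\qquad d\eta=-(f_x\xi+f_p\eta+e_2)\,ds+dM,\qquad\eta_T=g_x\xi_T+e_3.\tag{4}$$
The coefficients are the $I\times I$ submatrices of the Jacobians, evaluated at adapted real points or averaged over segments of such points. They inherit (M) and the bounds of Section 2. All processes are square integrable, and $M$ is a martingale.

**Lemma 5.** *There is $\kappa\in(0,1]$ with the following property. Let $\varphi>0$ be a Lipschitz function of time with $|\varphi'|\le\kappa\varphi$, and set*
$$S=\sup_s\varphi(s)\,\mathbb E(|\xi_s|_2^2+|\eta_s|_2^2),\qquad J=\mathbb E\int_t^T\varphi\,(|\xi|_2^2+|\eta|_2^2)\,ds,$$
$$\mathcal R=\mathbb E\Big[\varphi(t)|\xi_t|_2^2+\int_t^T\varphi\,(|e_1|_2^2+|e_2|_2^2)\,ds+\varphi(T)|e_3|_2^2\Big].$$
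*Then $S+J\le C\mathcal R$.*

*Proof.* Integrating $\varphi|\xi|_2^2$ forward and $\varphi\,\mathbb E|\eta|_2^2$ backward gives $S\le C(\mathcal R+J)$. Next,
$$d(\xi\cdot\eta)=\big(-Q(\xi,\eta)+\eta\cdot e_1-\xi\cdot e_2\big)\,ds+\xi\cdot dM.\tag{5}$$
Integrate (5) against $\varphi$. The condition on $g_x$ and the Cauchy–Schwarz inequality give
$$\mathbb E\int_t^T\varphi\,Q\,ds\le C\sqrt{\mathcal R(\mathcal R+J)}+\frac CN(\mathcal R+J)+\|\varphi'/\varphi\|_\infty J.\tag{6}$$

In Case II the left side is at least $(\mu-\Lambda/N)J$. Taking $\kappa=\min(1,\mu/4)$ gives $J\le C\mathcal R$.

In Case I we may take $\varphi=1$, since $\max\varphi\le e^T\min\varphi$. Put $\tilde Q=Q+\frac\Lambda N(|\xi|_2^2+|\eta|_2^2)\ge0$. Since $-b_p\ge\lambda I$, we have $|\eta|_2^2\le C(\tilde Q+|\xi|_2^2)$. Gronwall's lemma for $|\xi|_2^2$ then gives $J\le C(\mathcal R+\mathbb E\int\tilde Q\,ds)$. Together with (6), this again gives $J\le C\mathcal R$. ∎

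**Proposition 6.** *Equation (2) has a classical solution $P$ that is real-analytic in $x$, has bounded space derivatives of every positive order, and satisfies $\|DP\|_*\le C_*$ at real points.*

*Proof. A priori bound.* Suppose $P$ solves (2) on $[t,T]$ with bounded space derivatives of every positive order. Let $X$ be driven by $b(x,P)$ from $(t,x)$. Let $\xi$ be the derivative of $X$ with respect to $x$ in a unit direction supported on player $k$, and let $\eta_s=DP(s,X_s)\xi_s$. By Itô's formula, $(\xi,\eta)$ solves (4) with $e=0$. We apply Lemma 5 with $\varphi=1$ to three sets of players, treating the remaining players as forcing.

1. For all players, $S+J\le C$. Hence $|D_kP^k|\le C$.
2. For $I=\{j:j\ne k\}$, the forcing has size at most $CN^{-1/2}|\xi^k|$. Hence $S+J\le C/N$ for this subsystem.
3. For $I=\{i\}$ with $i\ne k$, the forcing has size at most
$$\frac CN\sum_{j\ne i}|\xi^j|\le \frac CN|\xi^k|+\frac C{\sqrt N}\Big(\sum_{j\ne k}|\xi^j|^2\Big)^{1/2}.$$
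Hence $|\eta^i_t|^2\le C/N^2$, that is, $|D_kP^i|\le C/N$.

So $\|DP\|_*\le C_*$, and we may take $C_*\ge1$.

*Local solutions.* Let $L=2C_*$. Let $\tilde g$ be holomorphic on some $\Omega_{r'}$, real at real points, and $L$-Lipschitz for $|\cdot|_\infty$. For $z\in\Omega_{r''}$, where $r''=\frac14\min(r',r_0/L)$, iterate the map $(X,Y)\mapsto(\hat X,\hat Y)$ given by
$$\hat X_s=z+\int_t^sb(X,Y)\,d\tau+\Sigma(W_s-W_t),\qquad \hat Y_s=\mathbb E_s\Big[\tilde g(\hat X_{T'})+\int_s^{T'}f(X,Y)\,d\tau\Big],$$
starting from $(z,0)$. Here $\mathbb E_s$ is conditional expectation given the increments of $W$ on $[t,s]$.

Suppose $T'-t\le\tau_0$, where $\tau_0$ is small in terms of $L$ and the Lipschitz constants of $b,f$ only. Then the map is a contraction in mean square, and it preserves the almost sure bounds
$$|X^z-X^{z'}|_\infty\le2|z-z'|_\infty,\qquad|Y^z-Y^{z'}|_\infty\le3L|z-z'|_\infty .$$
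With $z'=\operatorname{Re}z$, these bounds keep the iterates in the domains of $b,f,\tilde g$.

The iterates are holomorphic in $z$. So the limit $P(t,z):=Y_t$ is holomorphic and $3L$-Lipschitz on $\Omega_{r''}$. At real points this is the usual short-time construction [De], in which $P$ is continuous and $Y_s=P(s,X_s)$. By Cauchy's inequality and Vitali's theorem, the space derivatives of $P$ are bounded and jointly continuous. Itô's formula then gives (2), with terminal value $\tilde g$.

*Pasting.* Start from $\tilde g=g$ and $T'=T$. After each step, the a priori bound gives $\|DP\|_*\le C_*$ at real points. By Cauchy's inequality, $P(t,\cdot)$ is then $L$-Lipschitz on a thinner tube. Since $\tau_0$ does not depend on the width of the tube, finitely many steps reach $t=0$. ∎

## 4. Contraction in a uniform complex tube

Set
$$B(t,x)=b(x,P(t,x)),\qquad\Gamma=f_p+DP\,b_p,$$
with the Jacobians evaluated at $(x,P(t,x))$. Let $\mathcal W$ be the set of continuous paths in the range of $\Sigma$. For $\omega\in\mathcal W$, let $Z=Z^{t,z,\omega}$ solve
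$$Z_s=z+\int_t^sB(\tau,Z_\tau)\,d\tau+\omega_s-\omega_t .$$
Along $Z$, define propagators, equal to the identity at $s=\tau$, by
$$\partial_s\Phi(s,\tau)=DB(s,Z_s)\Phi(s,\tau),\qquad\partial_s\Psi(\tau,s)=\Psi(\tau,s)\Gamma(s,Z_s).$$

These propagators decouple (4). Take $z$ real, $\omega=\Sigma W$ and $A_s=DP(s,Z_s)$. Differentiating (2) shows that $A$ has drift $-(A\,DB+f_x+f_pA)$. With $y=\eta-A\xi$, system (4) along $Z$ therefore becomes
$$d\xi=(DB\,\xi+b_py+e_1)\,ds,\qquad dy=-(\Gamma y+e_2+Ae_1)\,ds+dM',\qquad y_T=e_3,\tag{7}$$
where $M'$ is a martingale.

**Lemma 7.** *There are $K\ge1$ and $\gamma>0$ such that, for all real $z$ and all $\omega\in\mathcal W$,*
$$\|\Phi(s,\tau)\|_*+\|\Psi(\tau,s)\|_*\le Ke^{-2\gamma(s-\tau)}.$$

*Proof.* The generators are bounded in $\|\cdot\|_*$. In Case I, take $\gamma=1$ and $K$ depending on $T$. In Case II it suffices, by Lemma 4(ii), to prove decay in $\|\cdot\|_{2\to2}$.

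Suppose $\Sigma=0$. Lemma 5 on $[\tau,T]$, with $e=0$ and $\varphi(s)=e^{\kappa(s-\tau)}$, gives the decay of $\Phi$.

For $\Psi$ we may assume $s\ge\tau+1$. Fix a real vector $v$ and put $\chi(s')=\min(1,(s-s')_+)$. Let $y_{s'}=\chi(s')\Psi(s',s)v$, extended by zero for $s'>s$, and solve the first equation of (7) with $\xi_\tau=0$ and $e_1=0$. Then (7) holds with $e_3=0$ and $|e_2|_2\le C|v|_2\mathbf 1_{[s-1,s]}$. Lemma 5 with $\varphi(s')=e^{-\kappa(s'-\tau)}$ gives
$$|\Psi(\tau,s)v|_2^2=|\eta_\tau|_2^2\le Ce^{-\kappa(s-\tau)}|v|_2^2.$$

Suppose instead that $H^i=\frac12|p|^2-F^i$. Then $DB=\Gamma=-DP$. Apply (5) to the Jacobian flow. Using $|\xi_s|_2\ge e^{-C(s-t)}|\xi_t|_2$ and $\mathbb E|\xi_T|_2^2\le C|\xi_t|_2^2$, we get
$$\xi_t\cdot DP(t,x)\xi_t=\mathbb E\Big[\int_t^TQ\,ds+\xi_T\cdot g_x\xi_T\Big]\ge\Big(c\min(1,T-t)-\frac CN\Big)|\xi_t|_2^2$$
with $c>0$. This holds at every real point, so $\Phi$ and $\Psi$ decay along every path. ∎

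**Proposition 8.** *There is $r_1\in(0,r_0/2]$ such that each $P(t,\cdot)$ extends holomorphically to $\Omega_{r_1}$, with $\|DP\|_*\le C$ and $|\operatorname{Im}P|_\infty\le r_0/4$ there.*

*Proof.* Fix a real point $(t,x)$. Let $X=Z^{t,x,\Sigma W}$ and $Y_s=P(s,X_s)$. For $\zeta\in E$ and bounded complex forcing $e$, solve (7) by
$$y_s=\mathbb E_s\Big[\Psi(s,T)e_3+\int_s^T\Psi(s,\tau)(e_2+Ae_1)\,d\tau\Big],\qquad\xi_s=\Phi(s,t)\zeta+\int_t^s\Phi(s,\tau)(b_py+e_1)\,d\tau .$$
Put $\mathcal T(\zeta,e)=(\xi,A\xi+y)$. Give bounded continuous adapted processes the essential supremum of $|\cdot|_\infty$ as norm. Lemma 7 yields $\|\mathcal T(\zeta,e)\|\le C(|\zeta|_\infty+\|e\|)$. The same bound holds for matrix-valued inputs and outputs measured in $\|\cdot\|_*$.

Let $e(\xi,\eta)$ consist of the first-order Taylor remainders of $b$ and $f$ at $(X,Y)$, and of $g$ at $X_T$. It is holomorphic for $\|(\xi,\eta)\|<r_0$ and vanishes at $0$. Its derivative acts by matrices whose $\|\cdot\|_*$-norm is at most $C\|(\xi,\eta)\|$. So for $|\zeta|_\infty<r_1$, with $r_1$ small, the equation
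$$(\xi,\eta)=\mathcal T\big(\zeta,e(\xi,\eta)\big)$$
has a unique solution in a ball of radius $Cr_1$, by contraction. The solution is holomorphic in $\zeta$. Differentiating the equation in $\zeta$ and using the matrix-valued bound gives $\|D_\zeta\eta_t\|_*\le C$.

For sufficiently small real $\zeta$, the difference between the solutions $(X,Y)$ started at $x+\zeta$ and at $x$ lies in that ball and solves the same equation. Thus $P(t,x+\zeta)=P(t,x)+\eta_t(\zeta)$. By real-analyticity this holds for all real $\zeta$ with $|\zeta|_\infty<r_1$.

We have extended $P(t,\cdot)$ to the complex ball of radius $r_1$ about every real point. Two such balls meet, if at all, in a convex set containing an open set of real points. So the extensions agree and define $P$ on $\Omega_{r_1}$. Finally, $|\operatorname{Im}P|_\infty\le C|\operatorname{Im}z|_\infty$, and we decrease $r_1$ if necessary. ∎

Let $\Pi_i$ be the projection that sets the $i$-th block to zero. Along $Z$, define
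$$\partial_s\Theta^i(t,s)=\Theta^i(t,s)\,\Pi_i\,DB(s,Z_s)^\top\Pi_i,\qquad\Theta^i(t,t)=\Pi_i .$$

**Lemma 9.** *After changing $K$ and $\gamma$, there is $r\in(0,r_1/4]$ such that, for $z\in\Omega_{2r}$ and $\omega\in\mathcal W$, the path $Z$ stays in $\Omega_{r_1/2}$ up to time $T$, and*
$$\|D_zZ_s\|_*+\|\Psi(t,s)\|_*+\|\Theta^i(t,s)\|_*\le Ke^{-\gamma(s-t)}.\tag{8}$$

*Proof.* By Cauchy's inequality, $DB$ and $\Gamma$ are Lipschitz on $\Omega_{r_1/2}$, from $|\cdot|_\infty$ to $\|\cdot\|_*$. Let $X$ be the real path from $\operatorname{Re}z$. Then $Z-X$ solves a linear equation whose matrix is within $C|Z-X|_\infty$ of $DB(s,X_s)$. For small $r$, Lemma 7, Lemma 4(i) and a continuity argument give $|Z_s-X_s|_\infty\le2Kr<r_1/2$. Lemma 4(i) then bounds $D_zZ_s=\Phi(s,t)$ and $\Psi(t,s)$.

Deleting the off-diagonal blocks in row $i$ and column $i$ of $DB^\top$ changes it by $O(N^{-1/2})$ in $\|\cdot\|_{2\to2}$. By Lemma 4(i) and (ii), the resulting propagator decays in $\|\cdot\|_*$. Its product with $\Pi_i$ is $\Theta^i$. ∎

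## 5. Proof of Theorem 1

### Step 1. Contraction regains a derivative

For $z\in\Omega_{2r}$, set
$$\rho(t,z)=\sup_{\omega\in\mathcal W}\ \sup_{s\in[t,T]}e^{\gamma(s-t)}|\operatorname{Im}Z^{t,z,\omega}_s|_\infty,\qquad\theta=1-\rho/r,\qquad\mathcal O=\{\theta>0\}.$$
The function $\rho$ is lower semicontinuous, hence Borel. By (8) it is $K$-Lipschitz in $z$, and $|\operatorname{Im}z|_\infty\le\rho\le K|\operatorname{Im}z|_\infty$. So each time slice of $\mathcal O$ is an open set between $\Omega_{r/K}$ and $\Omega_r$.

For $(t,z)\in\mathcal O$, concatenation of paths gives $\rho(s,Z_s)\le e^{-\gamma(s-t)}\rho(t,z)$. Equivalently,
$$\theta(s,Z_s)\ge1-e^{-\gamma(s-t)}\big(1-\theta(t,z)\big).\tag{9}$$

For Borel maps $V:\mathcal O\to E$ that are holomorphic in $z$, define
$$[V]=\sup_{\mathcal O}\theta^{1/2}|V|_2,\qquad\|V\|=\sup_{\mathcal O}|V|_2+\sup_{\mathcal O}\theta^{1/2}\|DV\|_{\infty\to2}.$$
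Both are complete norms. Let $U$ be $\Psi$ or $\Theta^i$, take $\omega=\Sigma W$, and put
$$\mathcal S_Uh(t,z)=\mathbb E\int_t^TU(t,s)\,h(s,Z_s)\,ds .$$
We claim that
$$\|\mathcal S_Uh\|\le C[h].\tag{10}$$

On the ball of radius $r\theta(t,z)/(2K)$ about $z$, we have $\theta\ge\theta(t,z)/2$. Cauchy's inequality therefore gives $\|Dh\|_{\infty\to2}\le C[h]\theta^{-3/2}$. Since (8) holds on $\Omega_{2r}$, the derivative of $U(t,s)$ at $z\in\Omega_r$, in any direction $|\zeta|_\infty\le1$, is at most $Ce^{-\gamma(s-t)}$ in $\|\cdot\|_*$. Hence $|\mathcal S_Uh|_2\le C[h]\,I_{1/2}$ and $\|D\mathcal S_Uh\|_{\infty\to2}\le C[h]\,I_{3/2}$, where by (9)
$$I_a:=\mathbb E\int_t^Te^{-\gamma(s-t)}\theta(s,Z_s)^{-a}\,ds\le\frac1\gamma\int_0^1\big(1-y(1-\theta(t,z))\big)^{-a}\,dy .$$
Evaluating the integral gives $I_{1/2}\le2/\gamma$ and $I_{3/2}\le2\theta^{-1/2}/\gamma$. This proves (10).

### Step 2. The differentiated Nash system

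Given a smooth solution of (1), put $p^i=D_iu^i$, $\beta=b(x,p)$ and $q^i=\Pi_iDu^i$, with blocks $q^{ij}$. Differentiating (1) gives
$$\begin{aligned}&(\partial_t+\mathcal L)p+Dp\,\beta+f(x,p)+R=0,\qquad R^i=\sum_{j\ne i}(D_i\beta^j)^\top q^{ij},\\&(\partial_t+\mathcal L)q^i+Dq^i\beta+\Pi_iD\beta^\top q^i-\Pi_iD_xH^i(x,p^i)=0,\end{aligned}\tag{11}$$
with $p(T)=g$ and $q^i(T)=\Pi_iDG^i$. We first solve (11) for unknowns $p$ and $q^i=\Pi_iq^i$, and recover $u$ afterwards.

Write $p=P+w$, $\delta=b(z,P+w)-B$ and $\mathcal D=\partial_t+\mathcal L+B\cdot D$. Then (11) reads
$$\mathcal Dw+\Gamma w+h^0=0,\qquad\mathcal Dq^i+\Pi_iDB^\top q^i+h^i=0,$$
where
$$\begin{aligned}h^0&=Dw\,\delta+\big(DP\,\delta+f(z,P+w)-f(z,P)-\Gamma w\big)+R,\\h^i&=Dq^i\,\delta+\Pi_iD\delta^\top q^i-\Pi_iD_xH^i(z,P^i+w^i).\end{aligned}$$
We therefore seek a fixed point of the map $(w,q)\mapsto(\hat w,\hat q)$ given by
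$$\hat w=\mathcal S_\Psi h^0,\qquad\hat q^i=\mathcal S_{\Theta^i}h^i+\mathbb E\big[\Theta^i(t,T)\,\Pi_iDG^i(Z_T)\big].\tag{12}$$

### Step 3. The fixed point

Put $\varepsilon=N^{-1/2}$ and $\|q\|=\max_i\|q^i\|$. Consider pairs that are real at real points and satisfy $\|w\|\le a\le\min(1,r_0/4)$ and $\|q\|\le c$. Let $\Delta$ denote the difference between two such pairs. We estimate the terms of $h^0$ and $h^i$ in turn.

*The drift correction.* The block $\delta^j$ is a holomorphic function of $(z,w^j)$ that vanishes at $w^j=0$. Its derivative in $w^j$ is bounded. By Cauchy's inequality, that derivative is also Lipschitz in $(z,w^j)$ for $|\cdot|_\infty$. So $|\Delta\delta^j|\le C|\Delta w^j|$ and, for $|\zeta|_\infty\le1$,
$$|D\Delta\delta^j\,\zeta|\le C|\Delta w^j|\,(1+|Dw^j\zeta|)+C|D\Delta w^j\,\zeta| .$$
Summing squares gives $\|\Delta\delta\|\le C\|\Delta w\|$. In particular, $\|\delta\|\le Ca$.

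*The bracket in $h^0$.* It equals $DP(\delta-b_pw)+\big(f(z,P+w)-f(z,P)-f_pw\big)$. Both Taylor remainders are quadratic in each block $w^j$. So the bracket has $|\cdot|_2$-norm at most $Ca^2$, and its difference is at most $Ca\|\Delta w\|$.

*The bilinear terms.* By (3) and $|\delta|_\infty\le|\delta|_2$,
$$[Dw\,\delta]\le\|w\|\,\|\delta\|,\qquad[Dq^i\delta]+[D\delta^\top q^i]\le2\|q\|\,\|\delta\| .$$

*The term $R$.* It is bilinear in $(D\beta,q)$, and
$$|R^i|\le\Big(\sum_{j\ne i}|D_i\beta^j|^2\Big)^{1/2}|q^i|_2.\tag{13}$$
Split $D\beta=DB+D\delta$. We have $\sum_{i\ne j}|D_iB^j|^2\le C$, and (3) controls the same sum for $D\delta$. The two parts of $R$ therefore have $[\cdot]$-norm at most $C\|q\|$ and $C\|\delta\|\,\|q\|$.

*The data.* By (A), $|\Pi_iD_xH^i|_2\le C\varepsilon$. By Cauchy's inequality, this vector is $C\varepsilon$-Lipschitz in $w^i$. The last term in (12) has $|\cdot|_2$-norm at most $C\varepsilon$ on $\Omega_{2r}$, so its $\|\cdot\|$-norm is at most $C\varepsilon$.

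Combining these bounds with (10), we obtain a constant $C_1$ such that
$$\begin{aligned}\|\hat w\|&\le C_1(a^2+c),&\|\Delta\hat w\|&\le C_1\big((a+c)\|\Delta w\|+\|\Delta q\|\big),\\\|\hat q\|&\le C_1(ac+\varepsilon),&\|\Delta\hat q\|&\le C_1\big((c+\varepsilon)\|\Delta w\|+a\|\Delta q\|\big).\end{aligned}$$
Choose $c=2C_1\varepsilon$ and $a=2C_1c$. For large $N$, the map (12) preserves our set. In the norm $\|w\|+\varepsilon^{-1/2}\|q\|$ its Lipschitz constant is at most $C\varepsilon^{1/2}<1$. So it has a fixed point, and $\|w\|+\|q\|\le C\varepsilon$.

### Step 4. Bounds of order $1/N$

The set $\{\theta\ge1/2\}$ is invariant by (9), and contains $[0,T]\times\Omega_{r/(2K)}$. On this set, both factors in (13) are $O(\varepsilon)$. Every other term of $h^0$ or $h^i$ is either $O(\varepsilon^2)$ by Step 3, or has blocks of size $O(1/N)$ by (A). Thus $|h^0|_\infty+|h^i|_\infty\le C/N$.

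Since $\|\cdot\|_*$ dominates $\|\cdot\|_{\infty\to\infty}$, (8) and (12) give
$$|w|_\infty+|q^i|_\infty\le C/N\qquad\text{on }[0,T]\times\Omega_{r/(2K)}.\tag{14}$$
By Cauchy's inequality, every block of $Dw$ and $Dq^i$ is $O(1/N)$ on $\Omega_{r_*}$, where $r_*=r/(4K)$.

### Step 5. Recovering the value functions

At real points the sources in (12) are bounded and Lipschitz in $x$. Hence $w$ and $q$ are continuous in $(t,x)$. By Vitali's theorem, so are all their space derivatives. The Markov property and Itô's formula now show that $(p,q)$ is $C^1$ in time and solves (11).

Let $\pi^i$ be the vector with $i$-th block $p^i$ and other blocks $q^{ij}$. Put
$$\ell^i=L^i(x,\beta^i)=-\beta^i\cdot p^i-H^i(x,p^i).$$
Since $\beta^i=-D_pH^i(x,p^i)$, we have $D\ell^i=-(D\beta^i)^\top p^i-D_xH^i$. So (11) is equivalent to
$$(\partial_t+\mathcal L+\beta\cdot D)\pi^i+D\beta^\top\pi^i+D\ell^i=0,\qquad\pi^i(T)=DG^i .$$

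Let $X$ be driven by $\beta$ from $(t,x)$, and define
$$u^i(t,x)=\mathbb E\Big[\int_t^T\ell^i(s,X_s)\,ds+G^i(X_T)\Big].$$
Differentiate under the expectation, and apply Itô's formula to $(D_xX_s)^\top\pi^i(s,X_s)$. This gives $Du^i=\pi^i$. The Markov property gives $(\partial_t+\mathcal L+\beta\cdot D)u^i+\ell^i=0$, which is (1). Since $Du^i$ extends holomorphically to the convex set $\Omega_{r_*}$, so does $u^i$. By Step 4 and Proposition 8, $u$ is regular and satisfies (b).

Suppose player $i$ uses any square-integrable adapted control $\alpha^i$, while the others keep the Lipschitz feedbacks $\beta^j$. By (1), the drift of $u^i(s,X_s)$ is $H^i(X,p^i)+\alpha^i\cdot p^i$. This is at least $-L^i(X,\alpha^i)$, with equality for $\alpha^i=\beta^i$. So the feedbacks form a Nash equilibrium.

For (c), the difference $\xi=X-X^{\rm ol}$ satisfies $\xi'=M\xi+\delta$, where $\|M-DB(s,X^{\rm ol}_s)\|_*\le C|\xi|_\infty$ and $|\delta|_\infty\le C/N$. Lemma 7, Lemma 4(i) and a continuity argument give $|\xi|_\infty\le C/N$.

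### Step 6. Uniqueness and vanishing noise

In this step only, constants may depend on $N$, $T$ and the solutions.

Let $\bar u$ be another regular solution. Its derivatives solve (11) with $\bar R$ bounded. Subtracting (2) gives
$$\big|(\partial_t+\mathcal L+\bar\beta\cdot D)(\bar p-P)\big|\le C(1+|\bar p-P|).$$
By Itô's formula and Gronwall's lemma, $\bar p-P$ is bounded at real points. Hence $v=\bar u-u$ has bounded gradient on a thin tube $\Omega_{r'}$. Choose $r'\le r_0$ so small that $p$ and $\bar p$ take values in $\Omega_{r_0}$, and $|\operatorname{Im}\beta|_\infty\le1$, on this tube.

Subtracting the two copies of (1) gives
$$(\partial_t+\mathcal L+\beta\cdot D)v+h=0,\qquad|h|\le C|Dv|,$$
with $h$ holomorphic on $\Omega_{r'}$. Here we used the boundedness of $\bar p-p$ and of $D_j\bar u^i$ for $j\ne i$. In particular, $v$ is bounded.

Suppose $v(T')=0$. For $n>1$ and $t\le T'$, put
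$$\theta'(t,z)=r'-|\operatorname{Im}z|_\infty-n(T'-t),\qquad m=\sup_{\theta'>0}\theta'|v|<\infty .$$
Cauchy's inequality gives $|h|\le Cm/\theta'^2$. Along the flow of $\beta$, the function $\theta'$ increases at rate at least $n-1$. Integrating along this flow gives $|v|\le Cm/((n-1)\theta')$. For large $n$ this forces $m=0$. So $v(t,\cdot)=0$ at real points, hence on all of $\Omega_{r'}$, whenever $T'-t<r'/n$. Iterating from $T'=T$ proves uniqueness and completes (a).

For (d), the bounds on $D^2u^i$ and $D_ju^i$ on $\Omega_{r_*}$ do not depend on $\Sigma$. For bounded $\Sigma$, equation (11) at $x=0$ and Gronwall's lemma bound $Du(t,0)$. Then (1) bounds $u$ and $\partial_tu$ locally in the tube. By the Arzelà–Ascoli theorem, every sequence $\Sigma_n\to0$ has a subsequence along which the solutions converge locally uniformly in the tube. The limit is a regular solution for $\Sigma=0$, and uniqueness identifies it. ∎

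## 6. Proof of Theorem 2

Put $\xi=X^{\rm ol}-\bar X$ and $\eta_s=P(s,X^{\rm ol}_s)-\bar Y_s$. This pair solves (4), with the Jacobians averaged along the segment joining the two solutions. We have $\xi_0=0$. The forcing comes from replacing $m_s$ by $m^i_{\bar X_s}$. By exchangeability, each of $e_1,e_2,e_3$ has mean square at most $N\vartheta_N$.

Fix $s_0$ and apply Lemma 5 with $\varphi(s)=e^{-\kappa|s-s_0|}$. Since $\int\varphi\le2/\kappa$, we obtain
$$\mathbb E\big(|\xi_{s_0}|_2^2+|\eta_{s_0}|_2^2\big)\le CN\vartheta_N .$$
By Theorem 1(b) and (c), the pairs $(X,p(s,X))$ and $(X^{\rm ol},P(s,X^{\rm ol}))$ differ by at most $C/N$ in each block. Finally, $\alpha=b(X,p)$, $\bar\alpha=b(\bar X,\bar Y)-e_1$, and $b$ is Lipschitz for $|\cdot|_2$. The theorem follows. ∎

## 7. Proof of Theorem 3

We use Hörmander's uniqueness theorem [Hö, Theorems 28.2.3 and 28.3.4] in the following form.

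> **Unique continuation.** Let $\mathcal P=\sum a^{jk}\partial_j\partial_k$ have real $C^1$ coefficients near $z_0$, with symbol $\mathfrak p$ and Hamiltonian field $H_{\mathfrak p}$. Let $\chi$ be smooth, with $\chi(z_0)=0$ and $\mathfrak p(z_0,\nabla\chi)\ne0$. Assume $H_{\mathfrak p}^2\chi>0$ at every nonzero real covector over $z_0$ where $\mathfrak p=H_{\mathfrak p}\chi=0$. Let $F$ be a vector-valued $C^1$ function whose distribution $\mathcal PF$ is a function satisfying $|\mathcal PF|\le C(|F|+|\nabla F|)$. If $F=0$ on $\{\chi>0\}$, then $F=0$ near $z_0$.

The complex part of Hörmander's pseudoconvexity condition is void here, because a real quadratic polynomial has no nonreal double root. The vector form follows by summing his Carleman estimate over the components. Friedrichs' lemma extends that estimate to such $C^1$ functions. If $\mathcal P$ is elliptic, every hypersurface is admissible, so a solution that vanishes on an open subset of a connected domain vanishes throughout.

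**The data.** Let $e(s)=e^{-1/s}\mathbf 1_{s>0}$. Choose $\nu>0$ and $k\in C_c^\infty((-2,2))$ such that $\|k''\|_\infty\le\frac12$ and, for small $|s|$,
$$k(1+s)=\nu\big(s-\tfrac12s^2+e(s)\big),\qquad k(-1-s)=\nu\big(-s-\tfrac12s^2\big).$$
Then $Q=|\eta|_2^2$ and $\xi\cdot g_x\xi\ge(1-2\|k''\|_\infty)|\xi|_2^2\ge0$, so (M) holds.

Suppose (1) has a $C^{1,2}$ solution. The equation shows that $\partial_tu$ is $C^1$ in $x$. Hence $Du$, and then $\partial_tu$, are $C^1$ in $(t,x)$. So $u\in C^2$.

**Reduction to two players.** Put $a(t)=(1+T-t)^{-1}$ and write
$$u^i(t,x)=\tfrac12a(t)(x^i)^2+U^i\big(a(t)-1,\,a(t)x\big).$$
Since $a'=a^2$, the functions $U^i$ satisfy, for small negative times,
$$\partial_tU^i=\tfrac12(\partial_iU^i)^2+\sum_{j\ne i}\partial_jU^j\,\partial_jU^i,\qquad U^i(0,x)=k*m^i_x(x^i).$$

Work near the point $x^1=1$, $x^2=0$, $x^j=10j$ for $j\ge3$. For $j\ge3$, the function $U^j$ has zero data near this point, and its equation is a homogeneous transport equation with $C^1$ coefficients. So $U^j$ vanishes nearby.

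Freeze $x^3,\dots,x^N$, and rename $x=x^1-1$, $y=x^2$, $u=U^1$, $v=U^2$. Near the origin, for $t\le0$,
$$u_t=\tfrac12u_x^2+v_yu_y,\qquad v_t=\tfrac12v_y^2+u_xv_x .$$
With $s=x-y$ and $\nu'=\nu/(N-1)$, the data at $t=0$ are
$$u=\nu'\big(s-\tfrac12s^2+e(s)\big),\qquad v=\nu'\big(-s-\tfrac12s^2\big).$$

**The solution depends only on $(t,s)$.** Let $\phi=u_x+u_y$, $\psi=v_x+v_y$ and $\mathcal V=\partial_t-u_x\partial_x-v_y\partial_y$. Then
$$\mathcal V\phi=u_y\psi_y,\qquad\mathcal V\psi=v_x\phi_x .$$
Both $\phi$ and $\psi$ vanish at $t=0$, and by these equations so do their first derivatives. Extend them by zero to $t>0$, and extend the coefficients as $C^1$ functions.

Apply $\mathcal V$ once more, in the sense of distributions. The commutators of $\mathcal V$ with $\partial_x$ and $\partial_y$ are first-order operators with bounded coefficients. So $F=(\phi,\psi)$ satisfies $|\mathcal PF|\le C|\nabla F|$, where $\mathcal P$ has symbol
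$$\mathfrak p=l^2-u_yv_x\,\xi_1\xi_2,\qquad l=\tau-u_x\xi_1-v_y\xi_2 .$$

Take $\chi=t$. Then $H_{\mathfrak p}t=2l$. At the origin, $u_y=v_x=-\nu'$ and $u_{xy}=v_{xy}=\nu'$. There the conditions $\mathfrak p=H_{\mathfrak p}t=0$ mean $l=0$ and $\xi_1\xi_2=0$. At such a nonzero covector,
$$H_{\mathfrak p}^2t=2u_yv_x\,(u_{xy}\xi_1^2+v_{xy}\xi_2^2)=2\nu'^3(\xi_1^2+\xi_2^2)>0 .$$
Hence $\phi=\psi=0$ near the origin. So $u$ and $v$ are functions of $(t,s)$ on a small half-disc in $\{t\le0\}$, where
$$u_t=\tfrac12u_s^2+u_sv_s,\qquad v_t=\tfrac12v_s^2+u_sv_s.\tag{15}$$

**The contradiction.** If $e$ is removed from the data, (15) has a local solution $(\bar u,\bar v)$ that is quadratic in $s$, obtained by solving ODEs for its coefficients. Put $A_1=\frac12(u_s+\bar u_s)$, $A_2=\frac12(v_s+\bar v_s)$ and $\mathcal V'=\partial_t-(A_1+A_2)\partial_s$. The differences $F_1=u-\bar u$ and $F_2=v-\bar v$ satisfy
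$$\mathcal V'F_1=A_1\partial_sF_2,\qquad\mathcal V'F_2=A_2\partial_sF_1 .$$
Hence $F=(F_1,F_2)$ satisfies $|(\mathcal V'^2-A_1A_2\partial_s^2)F|\le C|\nabla F|$. This operator is elliptic near the origin, where $A_1A_2=-\nu'^2<0$.

The function $F$ and its gradient vanish on $\{t=0,\ s<0\}$. Extend $F$ by zero to the quarter-disc $\{t>0,\ s<0\}$, and extend the coefficients as $C^1$ functions. By unique continuation, $F$ vanishes on the resulting three-quarter disc. By continuity it vanishes on $\{t=0,\ s>0\}$ near the origin. But $F_1(0,s)=\nu'e(s)>0$ for $s>0$. This contradiction proves the theorem. ∎
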